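\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sm}{\epsilon_*}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Worst-Case Convergence of the Lanczos Method \\ and Conjugate Gradients in Floating Point Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In exact arithmetic, the Lanczos and conjugate gradient (CG) methods solve an $n\times n$ positive definite system in $n$ iterations. In floating point arithmetic, Greenbaum's theorem guarantees only that they match the best polynomial on tiny intervals around the eigenvalues. Musco, Musco, and Sidford showed that such polynomials can require degree $\kappa^{1/5}$, where $\kappa$ is the condition number. They asked whether the algorithms themselves are this slow.

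We prove that they are. For every polynomially separated set of eigenvalues, we construct a sparse matrix of proportional dimension on which neither method beats the best polynomial on tiny intervals. For Lanczos, the same holds for general analytic matrix functions. The rounding errors are the ones actually produced by round-to-nearest arithmetic and the textbook matrix-vector loop. Consequently, with $p$ bits of precision, both methods need $\Omega(\sqrt{\kappa}\log(1/\epsilon))$ iterations in dimension only $O(p\log^2\kappa)$. As a function of dimension, the worst-case iteration count is $2^{\Theta(\sqrt n)}$, up to a factor $\log\kappa$.

We also find the exact exponent that replaces finite termination. For $m$ numerically distinct eigenvalues and unit roundoff $u=2^{-p}$, with $p\gg\log\kappa$ and $m,p\le\kappa^{o(1)}$, the worst-case iteration count is $\kappa^{\theta+o(1)}$, where $\theta\tan(\pi\theta)=\pi m/(\ln\kappa\,\ln(1/u))$.
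\end{abstract}

\section{Introduction}

Given a symmetric $\bv A\in\R^{n\times n}$, a vector $\bv b$, and a function $f$, the Lanczos method approximates $f(\bv A)\bv b$ using one matrix-vector product per iteration. For positive definite $\bv A$ and $f(x)=1/x$, it is mathematically equivalent to the conjugate gradient method \cite{HS52}.

The convergence of both methods is described by polynomials. For a compact set $E\subset(0,\infty)$, let
\[
\rho_k(E)=\min_{\substack{\deg r\le k\\ r(0)=1}}\ \max_{x\in E}|r(x)|,
\qquad
\delta_k(f,E)=\min_{\deg q<k}\ \max_{x\in E}|f(x)-q(x)|.
\]
In exact arithmetic, the $k^{\text{th}}$ iterate for a system with condition number $\kappa$ satisfies
\begin{equation}\label{eq:exact}
\norm{\bv b-\bv A\bv y_k}\le\sqrt\kappa\cdot\rho_k(\spec\bv A)\cdot\norm{\bv b}.
\end{equation}
Thus $m$ iterations suffice when $\bv A$ has $m$ distinct eigenvalues, however large $\kappa$ is. This ability to adapt to the spectrum is the main advantage of CG over Chebyshev iteration, which takes about $\sqrt\kappa$ steps.

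In floating point arithmetic, Greenbaum \cite{Gre89} showed that \eqref{eq:exact} essentially survives if each eigenvalue is replaced by a tiny interval. Write $\Lambda^{\eta}$ for the set of real points within distance $\eta$ of $\Lambda$. Musco, Musco, and Sidford \cite{MMS18} call polynomials that are accurate on $\Lambda^\eta$ \emph{stable}, and they proved that stability can be very expensive. For a set $\Lambda\subset[1/\kappa,1]$ of only $O(\log\kappa\log(1/\eta))$ points, a stable polynomial needs degree $\Omega(\kappa^{1/5})$.

That result limits a method of analysis, and it leaves open whether the algorithms converge faster than the analysis predicts. This is the main question posed in \cite{MMS18}. The same paper conjectures that the exponent $1/5$ can be raised to nearly $1/2$, and asks about the strength of tiny-interval bounds for other functions.

\section{Our contributions}

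We answer these questions in the worst case. All of our results concern binary arithmetic with $p$-bit significands, rounding to nearest, and unit roundoff $u=2^{-p}$. Section \ref{sec:prelim} specifies the implementations, which are the standard ones. All input entries are floating point numbers, so no error is made in storing the input. The letters $C$ and $c$ denote sufficiently large and sufficiently small positive absolute constants.

\subsection{Stable polynomials are necessary}

\begin{theorem}[Lanczos and CG Cannot Beat Stable Polynomials]\label{thm:main}
Let $0<\gamma\le1/2$, $k\ge1$, and $p\ge C\log(k/\gamma)$. Let $\Lambda\subset[\gamma,1]$ be any set of $m$ floating point numbers at pairwise distance at least $\gamma$. There is a symmetric positive definite $\bv A$, block diagonal with $m$ blocks of constant size, with the following properties. Its condition number is at most $C/\min\Lambda$, and its eigenvalues lie within $Cu$ of $\Lambda$ or of three further points. Moreover:
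\begin{enumerate}
\item[(a)] There is a $\bv b\ne\bv 0$ for which the iterates of both Lanczos and CG satisfy, for all $t\le k$,
\[
\norm{\bv b-\bv A\bv y_t}\ge\big(\rho_k(\Lambda^u)-u^{1/4}\big)\norm{\bv b}.
\]
\item[(b)] Let $f$ be analytic with $|f|\le M$ in the complex $\gamma$-neighborhood of $[\lambda_{\min}(\bv A),\lambda_{\max}(\bv A)]$, and real on the real axis. There is a $\bv b\neq\bv 0$ for which the Lanczos iterates satisfy, for all $1\le t\le k$,
\[
\norm{f(\bv A)\bv b-\bv y_t}\ge\big(\delta_k(f,\Lambda^u)-Mu^{1/4}\big)\norm{\bv b}.
\]
\end{enumerate}
\end{theorem}

The leading constant in both bounds is $1$. The dimension is $O(m)$ and does not depend on $k$, which may be exponentially large in $p$. Thus rounding errors can make a single small block as hard as a whole interval of eigenvalues, for exponentially many iterations.

\subsection{Iteration counts for linear systems}

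Theorem \ref{thm:main} turns lower bounds for polynomials into lower bounds for algorithms. We prove a polynomial bound with the optimal exponent and obtain the following.

\begin{theorem}[Iteration Lower Bound]\label{thm:sqrt}
Let $\kappa\ge C$, $0<\epsilon\le1/2$, and $p\ge C\log(\kappa/\epsilon)$. There is a positive definite system with condition number at most $\kappa$, dimension $O(p\log^2\kappa)$, and $O(1)$ nonzeros per row, on which Lanczos and CG need $\Omega(\sqrt\kappa\log(1/\epsilon))$ iterations to reach $\norm{\bv b-\bv A\bv y}\le\epsilon\norm{\bv b}$. For any fixed $0<\theta<1/2$, dimension $O(p\log\kappa)$ suffices to force $\Omega(\kappa^\theta\log(1/\epsilon))$ iterations.
\end{theorem}

The bound $O(\sqrt\kappa\log(\kappa/\epsilon))$ of \cite{MMS18} is therefore essentially tight, even when the dimension is polylogarithmic in $\kappa$. With fewer eigenvalues the exponent is smaller, and we determine it exactly.

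Consider positive definite systems whose condition number and dimension are at most $\kappa$, and whose eigenvalues lie within $Cu\norm{\bv A}$ of some set of $m$ points. For either algorithm, let $N(m,p,\kappa)$ be the largest number of iterations taken to reach $\norm{\bv b-\bv A\bv y}\le\norm{\bv b}/2$ on such a system.

\begin{theorem}[The Worst-Case Exponent]\label{thm:law}
Let $\kappa\to\infty$, with $p/\log\kappa\to\infty$ and $m,p\le\kappa^{o(1)}$. For both Lanczos and CG, $N(m,p,\kappa)=\kappa^{\theta+o(1)}$, where $\theta\in(0,1/2)$ solves
\begin{equation}\label{eq:law}
\theta\tan(\pi\theta)=\frac{\pi m}{\ln\kappa\cdot\ln(1/u)}.
\end{equation}
The lower bound is attained in dimension $O(m)$.
\end{theorem}

With $x=m/(\ln\kappa\ln(1/u))$, we have $\theta\approx\sqrt x$ for small $x$ and $\theta\approx\frac12-\frac1{2\pi^2x}$ for large $x$. Doubling the precision has the same effect on the exponent as halving the number of eigenvalues. The underlying estimates are not asymptotic, and they also give the worst case in terms of dimension.

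\begin{corollary}\label{cor:dim}
On every $n\times n$ positive definite system with condition number at most $\kappa$, where $\kappa\ge 3$ and $p\ge C\log(n\kappa)$, both methods halve the residual within $2^{O(\sqrt n)}\log\kappa$ iterations. For every large $n$, there are such $\kappa$ and $p$ and such a system for which they need $2^{\Omega(\sqrt n)}$ iterations.
\end{corollary}

In Section \ref{sec:apps} we also show that, at every precision $p\ge C\log n$, CG takes nearly $n^3$ bit operations on some sparse, polynomially conditioned system.

\subsection{Techniques and comparison to prior work}

A lower bound must show that rounding errors keep doing damage for many more than $n$ steps. It seems hopeless to follow the computed trajectory for so long. Instead, we build a symmetric block with a nearly double eigenvalue $\lambda$ whose \emph{computed} action on a certain plane is multiplication by the complex number $\lambda+\ii\eta$, where $\eta=2^{10}u$. The block arranges for some small entries to be lost in summation while their transposes are kept. The Ritz values are real, so they stay at distance $\eta$ from this number, and $\eta$ dominates all other rounding errors in the block. A determinant inequality then shows that the algorithm must make its polynomial small on a whole interval around $\lambda$.

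Our polynomial lower bound uses the weighted averaging idea of \cite{MMS18}, with a different weight and a sharp discretization estimate. The matching upper bound has to handle every placement of the eigenvalues. We use duality to reduce it to a growth estimate for a positive harmonic function, which we prove by a differential inequality in the style of Carleman.

The exact arithmetic counterpart of Theorem \ref{thm:main}(a) is due to Greenbaum \cite{Gre79}, and our choice of $\bv b$ follows the same duality. In finite precision, Greenbaum and Strako\v s \cite{GS92} observed experimentally that CG resembles exact CG on tight clusters; see also \cite{CLS22}. Upper bounds go back to Paige \cite{Pai76,Pai80} and Greenbaum \cite{Gre89}, and were extended to some other functions in \cite{DGK98}. We use Chen's recent form of Greenbaum's theorem \cite{Che26}. Its intervals have width linear in $u$, which is needed for the constant in \eqref{eq:law}.

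Sinha \cite{Sin26} gives explicit round-to-nearest trajectories, including two-dimensional examples with $u\kappa>1$. He also studies sufficient precision for convergence within $n$ steps, and obstructions for degree-$n$ polynomials. We know of no earlier iteration lower bound for either algorithm that is superpolynomial in $n$ when $u\kappa$ is small.

\section{Notation and finite precision preliminaries}\label{sec:prelim}

\textbf{Notation.} Matrices and vectors are bold, and $\norm{\cdot}$ is the Euclidean or spectral norm. We write $\bv 1_S$ for the indicator vector of a set $S$.

\medskip\noindent\textbf{Arithmetic.} Each scalar operation is rounded to nearest, with ties to even, as in IEEE 754. Multiplications and additions are rounded separately. As in \cite{MMS18}, we ignore overflow and underflow. We use $\fl(\pm2^jx)=\pm2^j\fl(x)$ and $|\fl(x)-x|\le u\min(|x|,|\fl(x)|)$. We also use \emph{absorption}:
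\begin{equation}\label{eq:absorb}
\fl(s+x)=s\quad\text{if $s$ is a floating point number and } |x|\le u|s|/4.
\end{equation}
Entry $i$ of $\fl(\bv A\bv v)$ is computed by the loop $s\gets\fl(s+\fl(A_{ij}v_j))$ for $j=1,\dots,n$, starting from $s=0$. Other inner products may be summed in any order.

\medskip\noindent\textbf{Algorithms.} The Lanczos method is Algorithm 1 of \cite{MMS18}. It sets $\bv q_0=\bv 0$, $\beta_1=0$, $\bv q_1=\bv b/\norm{\bv b}$, and repeats
\[
\bv w\gets\bv A\bv q_t-\beta_t\bv q_{t-1},\quad
\alpha_t\gets\bv w^T\bv q_t,\quad
\bv w\gets\bv w-\alpha_t\bv q_t,\quad
\beta_{t+1}\gets\norm{\bv w},\quad
\bv q_{t+1}\gets\bv w/\beta_{t+1}.
\]
After $t$ steps, let $\bv Q=[\bv q_1,\dots,\bv q_t]$, and let $\bv T$ be symmetric tridiagonal with diagonal $\alpha_1,\dots,\alpha_t$ and off-diagonal $\beta_2,\dots,\beta_t$. The output is $\bv y_t=\norm{\bv b}\bv Qf(\bv T)\bv e_1$, with $f(x)=1/x$ for linear systems. We take this last formula as exact. Evaluating it to accuracy $u\poly(nk/\gamma)M\norm{\bv b}$, with $M=1$ for linear systems, changes none of the results.

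The CG method is that of \cite{HS52}. It sets $\bv y_0=\bv 0$, $\bv r_0=\bv d_0=\bv b$, and repeats
\begin{align*}
a_t&\gets\frac{\bv r_t^T\bv r_t}{\bv d_t^T(\bv A\bv d_t)},&
\bv y_{t+1}&\gets\bv y_t+a_t\bv d_t,&
\bv r_{t+1}&\gets\bv r_t-a_t(\bv A\bv d_t),\\
c_t&\gets\frac{\bv r_{t+1}^T\bv r_{t+1}}{\bv r_t^T\bv r_t},&
\bv d_{t+1}&\gets\bv r_{t+1}+c_t\bv d_t.
\end{align*}
The methods stop if $\beta_{t+1}=0$ or $\bv r_{t+1}=\bv 0$, respectively.

\medskip\noindent\textbf{Local error bounds.} Let $\bv D$ be symmetric with spectrum in $[\gamma,1]$. Suppose that every product in a run of at most $k$ steps satisfies $\norm{\fl(\bv A\bv v)-\bv D\bv v}\le u\poly(n)\norm{\bv v}$, and that $p\ge C\log(nk/\gamma)$. Usually $\bv D=\bv A$, but we will also use another choice. Let $\nu$ denote a bound of the form $u\poly(nk/\gamma)$.

\begin{theorem}[{Paige \cite{Pai76,Pai80}; see also \cite[Theorem 8]{MMS18} and \cite[\S3]{Che26}}]\label{thm:paige}
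The Lanczos quantities satisfy
\[
\norm{\bv D\bv Q-\bv Q\bv T-\beta_{t+1}\bv q_{t+1}\bv e_t^T}\le\nu,\qquad
\big|\norm{\bv q_t}-1\big|\le\nu,\qquad
\beta_{t+1}|\bv q_t^T\bv q_{t+1}|\le\nu.
\]
The eigenvalues of $\bv T$ lie within $\nu$ of $[\lambda_{\min}(\bv D),\lambda_{\max}(\bv D)]$.
\end{theorem}

Put $\chi(s)=\det(s\bv I-\bv T)$ and $\Pi=\beta_2\cdots\beta_{t+1}$. Cramer's rule gives $\Pi/\chi(s)=\beta_{t+1}\bv e_t^T(s\bv I-\bv T)^{-1}\bv e_1$. So if $s$ is at distance $\Omega(\gamma)$ from the spectral interval of $\bv D$, then $\Pi/|\chi(s)|=O(1/\gamma)$ and
\begin{equation}\label{eq:resolvent}
(s\bv I-\bv D)^{-1}\bv q_1-\bv Q(s\bv I-\bv T)^{-1}\bv e_1=\frac{\Pi}{\chi(s)}(s\bv I-\bv D)^{-1}\bv q_{t+1}+O(\nu).
\end{equation}
For linear systems, taking $s=0$ gives
\begin{equation}\label{eq:residual}
(\bv b-\bv D\bv y_t)/\norm{\bv b}=\frac{\Pi}{\chi(0)}\bv q_{t+1}+O(\nu).
\end{equation}

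Analogous local estimates for CG are standard \cite{Gre89,ST02}. Appendix \ref{app:cg} proves the version that we need.

\begin{lemma}[Local Errors of CG]\label{lem:cg}
Until CG stops, $a_t>0$ and $1/a_t+c_{t-1}/a_{t-1}\le2$, where the second term is absent for $t=0$. Every iterate satisfies $\norm{\bv b-\bv D\bv y_t-\bv r_t}\le\nu\norm{\bv b}$. The three displayed bounds of Theorem \ref{thm:paige} hold for
\[
\bv q_{t+1}=(-1)^t\bv r_t/\norm{\bv r_t},\qquad
\alpha_{t+1}=1/a_t+c_{t-1}/a_{t-1},\qquad
\beta_{t+2}=\sqrt{c_t}/a_t.
\]
\end{lemma}

The following form of Greenbaum's bound is derived in Appendix \ref{app:upper}.

\begin{theorem}[Upper Bound, after \cite{Gre89,Che26}]\label{thm:green}
If $\spec\bv A\subset[\gamma,1]$ and $p\ge C\log(nk/\gamma)$, then within $k$ steps either method produces $\bv y$ with
\[
\norm{\bv b-\bv A\bv y}\le\big(2\gamma^{-1/2}\rho_k((\spec\bv A)^\nu)+\nu\big)\norm{\bv b}.
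\]
\end{theorem}

\section{Hard instance construction}\label{sec:block}

Throughout this section and the next, $\eta=2^{10}u$ and $p$ is larger than an absolute constant.

\begin{lemma}[A Symmetric Block with a Complex Computed Eigenvalue]\label{lem:block}
Let $0<\lambda_*\le\lambda\le1$ be floating point numbers. There is a symmetric floating point matrix $\bv G$ of order $1076$, and disjoint coordinate sets $X,Y$ of sizes $210$ and $150$, such that:
\begin{enumerate}
\item[(i)] For all floating point $x,y$, we have $\fl(\bv G(x\bv 1_X+y\bv 1_Y))=x'\bv 1_X+y'\bv 1_Y$, where
\[
|x'+\ii y'-(\lambda+\ii\eta)(x+\ii y)|\le10u\,|x+\ii y|.
\]
\item[(ii)] $\norm{\bv G-\bv G_0}=O(u)$ for a symmetric $\bv G_0$ with $\bv G_0\bv 1_X=\lambda\bv 1_X$ and $\bv G_0\bv 1_Y=\lambda\bv 1_Y$. The other eigenvalues of $\bv G_0$ lie in $\{\mu_1,\mu_2,\mu_3\}$, where $\mu_1/\lambda_*$, $\mu_2$, and $\mu_3$ are positive absolute constants.
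\end{enumerate}
\end{lemma}

The difficulty in (i) is that all rows in $X$ must return exactly the same number, and likewise for $Y$. Any discrepancy would excite the other eigenvectors. We first build a matrix on $X\cup Y$ with this property, and then append coordinates to control its spectrum.

\subsection{The entries}

Let $B=2^{12}$, so that $\eta=uB/4$. Let $\Gamma$ be a constant power of two, chosen below. A \emph{single} is a coordinate with diagonal entry $\lambda$. A \emph{cell} is a group of ten coordinates carrying the following symmetric matrix. Column numbers are in brackets.
\[
\begin{array}{c|l}
\text{row } i&\text{nonzero entries}\\ \hline
1&\Gamma\,[1],\ -\Gamma\,[4],\ 2\lambda\,[5],\ -\lambda\,[6]\\
2,3&2\lambda\,[i],\ -\lambda\,[5]\\
4&-\Gamma\,[1],\ 2\Gamma\,[4],\ -\Gamma\,[5],\ \lambda/2\,[7],\ \lambda/2\,[8]\\
5&2\lambda\,[1],\ -\lambda\,[2],\ -\lambda\,[3],\ -\Gamma\,[4],\ \Gamma\,[5],\ \lambda/2\,[9],\ \lambda/2\,[10]\\
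6&-\lambda\,[1],\ 2\lambda\,[6]\\
7,8&\lambda/2\,[4],\ \lambda/2\,[i]\\
9,10&\lambda/2\,[5],\ \lambda/2\,[i]
\end{array}
\]
Each row sums to $\lambda$. On a constant vector with value $x$, every partial sum is zero or a signed power of two times $x$ or $\fl(\lambda x)$. All additions are therefore exact, and every row returns $\fl(\lambda x)$. In rows 4 and 5, the partial sum after column 5 is zero.

We use one cell in $X$, two cells in $Y$, and three groups of singles $\mathcal P,\mathcal Q,\mathcal R$, in this order:
\[
\begin{array}{c|c|c|c|c|c|c|c}
\text{group}&\text{cell, 1--4}&\mathcal P&\text{cell, 5}&\text{two cells}&\text{cell, 6--10}&\mathcal Q&\mathcal R\\ \hline
\text{set}&X&X&X&Y&X&X&Y\\
\text{size}&4&180&1&20&5&20&130
\end{array}
\]
Call coordinates 4 and 5 of the two $Y$ cells the four \emph{sinks}. The nonzero entries between $X$ and $Y$, placed symmetrically, are as follows.
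\begin{enumerate}
\item For $i,j\in\{4,5\}$, join coordinate $i$ of the $X$ cell to coordinate $j$ of each $Y$ cell by $(-1)^{i+j}B$.
\item Join each coordinate of $\mathcal P$ to the four sinks, in order, by $\eta,-\eta,-\eta,-\eta$.
\item Match $\mathcal Q$ to the twenty coordinates of the $Y$ cells, using entries $\eta$.
\item Give each coordinate of the $X$ cell five private neighbors in $\mathcal R$, with entries $\eta,-\eta,-\eta,-\eta,\eta$ in order. Give each coordinate of $\mathcal Q$ four private neighbors in $\mathcal R$, with entries $-\eta,-\eta,-\eta,\eta$ in order. This uses all $50+80$ coordinates of $\mathcal R$.
\item Exactly $90$ coordinates of $\mathcal R$ received an entry $-\eta$. Give each of them two private neighbors in $\mathcal P$, with entries $\eta$. This uses each coordinate of $\mathcal P$ once.
\end{enumerate}

\subsection{The computed product}

\begin{proof}[Proof of Lemma \ref{lem:block}(i) on $X\cup Y$]
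We claim that every row in $X$ returns the left-to-right floating point sum of
\begin{equation}\label{eq:xword}
\fl(\lambda x),\ \eta y,\ -\eta y,\ -\eta y,\ -\eta y,\ \eta y.
\end{equation}
For a row in $\mathcal P$, these are exactly its terms. For a row in $\mathcal Q$, the first two terms are interchanged, which has no effect. Rows 4 and 5 of the $X$ cell meet two cancelling pairs $\pm By,\mp By$ when their partial sum is zero, so these pairs have no effect. Hence each row of the $X$ cell reaches $\fl(\lambda x)$, and then meets the other five terms in $\mathcal R$.

We claim next that every row in $Y$ returns $\fl(\fl(\lambda y)+\eta x)$. A sink first meets $\pm Bx$. It then meets $180$ terms $\pm\eta x$ from $\mathcal P$, all of which are absorbed by \eqref{eq:absorb}. The next term, $\mp Bx$, returns its partial sum to zero. Thus every row of a $Y$ cell, sink or not, reaches $\fl(\lambda y)$ and then adds $\eta x$ from $\mathcal Q$. A row in $\mathcal R$ first meets either $\eta x$ alone, or $\eta x,\eta x,-\eta x$ in some order. This gives exactly $\eta x$, to which it adds $\fl(\lambda y)$.

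The usual error bound for summation now gives $|x'-(\lambda x-\eta y)|\le7u|x+\ii y|$ and $|y'-(\lambda y+\eta x)|\le3u|x+\ii y|$.
\end{proof}

\subsection{The spectrum}

\begin{proof}[Completion of the proof of Lemma \ref{lem:block}]
Deleting the entries $\pm\eta$ changes the matrix by $O(u)$. What remains has the form $\bv G_1=\Gamma\bv L+B\bv F+\lambda\bv H$, with $\bv L,\bv F,\bv H$ independent of $\lambda$. Here $\bv L$ is the graph Laplacian of the edges $\{1,4\}$ and $\{4,5\}$ in the three cells. Both $\bv 1_X$ and $\bv 1_Y$ are eigenvectors of $\bv G_1$ with eigenvalue $\lambda$.

\medskip\noindent\textbf{Positivity.} Let $d_0,d_1,d_2$ be the differences $v_4-v_5$ in the three cells. Then $\bv v^T\bv F\bv v=2d_0(d_1+d_2)$, so $\pm\bv F\preceq2\bv L$. On $\ker\bv L$, coordinates $1,4,5$ of a cell share a value $s$, and the cell contributes
\[
\tfrac12s^2+2\sum_{i\in\{2,3,6\}}(v_i-s/2)^2+\tfrac12\sum_{i=7}^{10}(v_i+s)^2
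\]
to $\bv v^T\bv H\bv v$. Each single contributes its square. So $\bv H$ is positive definite on $\ker\bv L$, and hence $C\bv L+\bv H\succeq c\bv I$. Taking $\Gamma\ge2B+C+1$ gives $\bv G_1\succeq\bv L+c\lambda\bv I$. Thus $\bv G_1$ is within constant factors of $\bv L+\lambda\bv I$ in the semidefinite order.

\medskip\noindent\textbf{Reduction to three further eigenvalues.} Let $\bv M$ be the restriction of $\bv G_1$ to the $358$-dimensional space $\{\bv 1_X,\bv 1_Y\}^\perp$. Set $\mu_1=c\lambda_*$ so that $\bv M\succeq2\mu_1\bv I$, and fix a constant $\mu_2\ge\norm{\bv M}$.

Extend the edges of $\bv L$ to a spanning tree of $X$ and a spanning tree of $Y$. Let $\bv W$ have a row $\omega_e(\bv e_i-\bv e_j)^T$ for each tree edge $e=\{i,j\}$. We take $\omega_e$ to be a power of two, with $\omega_e^2$ within a factor of four of $C_1$ on the edges of $\bv L$, and of $C_1\lambda$ on the other edges. On $\{\bv 1_X,\bv 1_Y\}^\perp$, the matrix $\bv S=\bv W^T\bv W$ is within constant factors of $C_1\bv M$. Choosing first the constant $C_1$ and then the constant $\mu_3$ large enough gives
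\begin{equation}\label{eq:sandwich}
(\bv M-\mu_1\bv I)(\mu_2\bv I-\bv M)\preceq\bv S\preceq(\bv M-\mu_1\bv I)(\mu_3\bv I-\bv M).
\end{equation}
We now use a Naimark dilation. For $j=1,2,3$, put
\[
\bv P_j=\frac{\bv S+\prod_{i\ne j}(\bv M-\mu_i\bv I)}{\prod_{i\ne j}(\mu_j-\mu_i)}.
\]
These matrices are positive semidefinite by \eqref{eq:sandwich} and the choice of $\mu_2$. Lagrange interpolation gives $\sum\bv P_j=\bv I$, $\sum\mu_j\bv P_j=\bv M$, and $\sum\mu_j^2\bv P_j=\bv M^2+\bv S$.

Stacking the $\bv P_j^{1/2}$ therefore gives orthonormal columns. In an orthonormal basis extending these columns, $\mu_1\bv I\oplus\mu_2\bv I\oplus\mu_3\bv I$ has upper left block $\bv M$ and a lower left block $\bv Z$ with $\bv Z^T\bv Z=\bv S$. After rotating the last $716$ basis vectors, $\bv Z$ is $\bv W$ padded with zero rows. Call this padded matrix $\bv W'$ and the lower right block $\boldsymbol\Delta$. Then
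\[
\bv G_0=\begin{bmatrix}\bv G_1&\bv W'^T\\ \bv W'&\boldsymbol\Delta\end{bmatrix}
\]
has the spectrum in (ii). To obtain $\bv G$, restore the entries $\pm\eta$ and round the entries of $\boldsymbol\Delta$.

The vector $x\bv 1_X+y\bv 1_Y$ vanishes on the new coordinates, so the old rows are unaffected. Each new row meets at most two nonzero terms, and they cancel exactly. Thus (i) still holds.
\end{proof}

\noindent\textbf{Remark.} Left-to-right summation can be replaced by any summation tree shared by all rows. A binary tree with $2^s$ leaves has a path of length $s$. Picking one leaf from each subtree hanging off this path gives $s$ positions that are summed sequentially when all other terms vanish. We can repeat this selection for each block. At most a constant number of coordinates remain; they receive diagonal entry $\lambda_*$ and a zero in $\bv b$.

\section{Lanczos and CG on the hard instance}\label{sec:run}

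We now prove Theorem \ref{thm:main}. Write $\Lambda=\{\lambda_1,\dots,\lambda_m\}$, $\zeta_j=\lambda_j+\ii\eta$, and $I_j=[\lambda_j-u,\lambda_j+u]$. Let $\bv A$ be the direct sum of the blocks $\bv G$ for $\lambda_1,\dots,\lambda_m$, with $\lambda_*=\min\Lambda$. Lemma \ref{lem:block}(ii) gives the spectral claims of the theorem. Let $\bv A_0$ be the direct sum of the blocks $\bv G_0$, and let $\bv D=\bigoplus_j\lambda_j\bv I$.

Note that $n=O(1/\gamma)$. We write $\sm$ for any bound of the form $\sqrt u\poly(k/\gamma)$. The hypothesis on $p$ makes each such bound smaller than $u^{1/4}$.

Call a real vector \emph{patterned} if its $j^{\text{th}}$ block is $x_j\bv 1_X+y_j\bv 1_Y$ for every $j$. Its \emph{block values} are $z_j=x_j+\ii y_j$, and its squared norm is at least $150\sum_j|z_j|^2$. For a probability vector $(w_j)$, chosen later, let $\bv b$ have $x_j=0$ and $y_j=\fl(\sqrt{w_j})$. The block values of $\bv b/\norm{\bv b}$ then satisfy $150|z_j|^2=(1+O(u))w_j$.

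By Lemma \ref{lem:block}(i), every vector that either algorithm computes from $\bv b$ is patterned. Rounding such a vector multiplies each block value by a complex factor $1+\delta$ with $|\delta|\le u$. Equally, it divides each block value by such a factor. For patterned $\bv v$ we have $\bv A_0\bv v=\bv D\bv v$, and both $\bv A\bv v$ and $\fl(\bv A\bv v)$ are within $O(u)\norm{\bv v}$ of $\bv D\bv v$. So the local bounds of Section \ref{sec:prelim} apply with this $\bv D$.

\subsection{Two scalar estimates}

\begin{lemma}[Determinant Bound]\label{lem:det}
Let $\bv J$ be real symmetric of order $N$, with eigenvalues $\tau_l$. Let $\bv J'$ be complex tridiagonal with $\norm{\bv J'-\bv J}\le\phi\le\im\omega$. If $(\omega\bv I-\bv J')\bv z=\xi\bv e_N$, then
\[
|\xi|\prod_{l<N}|J'_{l,l+1}|\ \ge\ |z_1|\prod_{l\le N}(|\omega-\tau_l|-\phi).
\]
\end{lemma}
\begin{proof}
By the adjugate formula, the left side equals $|z_1|\,|\det(\omega\bv I-\bv J')|$. The singular values of $\omega\bv I-\bv J$ are $|\omega-\tau_l|$. By Weyl's inequality, the perturbation moves each of them by at most $\phi$.
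\end{proof}

Given real $\tau_1,\dots,\tau_t$ with $t\le k$, set $\tilde\tau_l=\lambda_j$ if $|\tau_l-\lambda_j|\le\sqrt u$ for some $j$, and $\tilde\tau_l=\tau_l$ otherwise. Let $\chi(x)=\prod(x-\tau_l)$ and $\tilde\chi(x)=\prod(x-\tilde\tau_l)$. The second polynomial will be our stable polynomial. If all $\tau_l$ are positive, then $|\tilde\chi(0)/\chi(0)-1|\le\sm$.

\begin{lemma}[From Points to Intervals]\label{lem:snap}
Let $d_j(\tau)=\max(u,\ |\lambda_j-\tau|-\eta/\gamma)$. Then
$\prod_ld_j(\tau_l)\ge(1-\sm)\max_{I_j}|\tilde\chi|$.
\end{lemma}
\begin{proof}
Fix $x\in I_j$ and compare the factors. If $\tilde\tau_l=\lambda_j$, then $|x-\tilde\tau_l|\le u\le d_j(\tau_l)$. If $\tau_l$ is farther than $\sqrt u$ from $\Lambda$, then $|x-\tilde\tau_l|\ge\sqrt u/2$, and it exceeds $d_j(\tau_l)$ by at most $O(u/\gamma)$. If $\tilde\tau_l$ is another point of $\Lambda$, then $|x-\tilde\tau_l|\ge\gamma/2$, and it exceeds $d_j(\tau_l)$ by at most $O(\sqrt u)$. In every case $d_j(\tau_l)\ge(1-O(\sqrt u/\gamma))|x-\tilde\tau_l|$.
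\end{proof}

\subsection{The Lanczos method}

Fix a block $j$ and a time $t\le k$, and let $z_{l,j}$ be the block value of $\bv q_l$. By Theorem \ref{thm:paige}, the entries of $\bv T$ have magnitude at most $2$. Combining Lemma \ref{lem:block}(i) with the five roundings in the vector update gives
\[
\beta_{l+1}z_{l+1,j}=(\zeta_j-\alpha_l+\xi_l)z_{l,j}-(\beta_l+\xi_l')z_{l-1,j},\qquad|\xi_l|,|\xi_l'|\le50u.
\]
Apply Lemma \ref{lem:det} with $\bv J=\bv T$, $\omega=\zeta_j$, and $\phi=100u$. Each factor $|\zeta_j-\tau_l|-\phi$ is at least $d_j(\tau_l)$. Lemma \ref{lem:snap}, applied to the eigenvalues of $\bv T$, then gives
\begin{equation}\label{eq:lanczos}
\Pi\,|z_{t+1,j}|\ge(1-\sm)\,|z_{1,j}|\max_{I_j}|\tilde\chi|.
\end{equation}
The same argument applies to the vector before normalization, so the method does not stop early.

\subsection{The conjugate gradient method}

Fix a block $j$, and let $R_l,P_l$ be the block values of $\bv r_l,\bv d_l$. They satisfy
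\[
(1+\delta_l)R_{l+1}=R_l-a_l(\zeta_j+\xi_l)P_l,\qquad
(1+\delta'_l)P_l=R_l+(1+\delta''_l)c_{l-1}P_{l-1},
\]
with $|\xi_l|\le12u$ and $|\delta_l|,|\delta'_l|,|\delta''_l|\le u$. Terms with index $-1$ are absent. Let $\omega=\sqrt{\zeta_j}$ be the principal square root, and set
\[
s_l=\frac{(-1)^l}{\sqrt{c_0\cdots c_{l-1}}},\qquad z_{2l+1}=s_lR_l,\qquad z_{2l+2}=s_l\,\omega\sqrt{a_l}\,P_l.
\]
The two recurrences become
\begin{align*}
\omega z_{2l+1}&=(1+\delta''_l)\sqrt{c_{l-1}/a_{l-1}}\;z_{2l}+(1+\delta'_l)\,a_l^{-1/2}z_{2l+2},\\
(\omega+\xi_l/\omega)z_{2l+2}&=a_l^{-1/2}z_{2l+1}+(1+\delta_l)\sqrt{c_l/a_l}\;z_{2l+3}.
\end{align*}
For $l=t-1$, we read the last term as $-(1+\delta_l)s_la_l^{-1/2}R_t$, which makes sense even if $\bv r_t=\bv 0$.

Let $\bv J$ be symmetric tridiagonal of order $2t$, with zero diagonal and off-diagonal entries
\[
a_0^{-1/2},\ \sqrt{c_0/a_0},\ a_1^{-1/2},\ \dots,\ a_{t-1}^{-1/2}.
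\]
By Lemma \ref{lem:cg}, these entries are at most $\sqrt2$. The eigenvalues of $\bv J$ are $\pm\sqrt{\tau_1},\dots,\pm\sqrt{\tau_t}$, where $0<\tau_l\le8$ and $\prod\tau_l=|\det\bv J|=\prod_{l<t}a_l^{-1}$.

Lemma \ref{lem:det} applies with $\phi=100u/|\omega|$, and $\im\omega\ge\eta/(2|\omega|)\ge2\phi$. Its left side is $(1+O(tu))|R_t|\prod_{l<t}a_l^{-1}$. On its right side, each pair of factors satisfies
\[
(|\omega-\sqrt{\tau_l}|-\phi)(|\omega+\sqrt{\tau_l}|-\phi)\ge\max\big(\tfrac14|\zeta_j-\tau_l|,\ |\zeta_j-\tau_l|-10\phi\big)\ge d_j(\tau_l).
\]
The numbers $\tau_l$ do not depend on the block. Applying Lemma \ref{lem:snap} to them gives
\begin{equation}\label{eq:cg}
|R_t|\ge(1-\sm)\,|R_0|\max_{I_j}|\tilde\chi/\tilde\chi(0)|.
\end{equation}
In particular, CG does not stop early either.

\subsection{Completing the analysis}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Part (a).} The expression $\sum_jw_j\max_{I_j}|r|^2$ is linear in $w$ and convex in $r$. By the minimax theorem, we can choose $w$ so that
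\[
\sum_jw_j\max_{I_j}|r|^2\ge\rho_k(\Lambda^u)^2\quad\text{for all $r$ with $\deg r\le k$ and $r(0)=1$}.
\]
Apply this to $r=\tilde\chi/\tilde\chi(0)$. For CG, squaring \eqref{eq:cg} and summing over blocks gives $\norm{\bv r_t}\ge(1-\sm)\rho_k(\Lambda^u)\norm{\bv b}$. For Lanczos, \eqref{eq:lanczos} similarly gives $\norm{\Pi\bv q_{t+1}/\chi(0)}\ge(1-\sm)\rho_k(\Lambda^u)$.

Lemma \ref{lem:cg} and \eqref{eq:residual} transfer these bounds to $\bv b-\bv D\bv y_t$. Finally, $\bv y_t$ is patterned and has norm at most $\poly(k/\gamma)\norm{\bv b}$. Replacing $\bv D$ by $\bv A$ therefore costs at most $\sm\norm{\bv b}$.

\medskip\noindent\textbf{Part (b).} This time choose $w$ so that $\sum_jw_j\max_{I_j}|f-q|^2\ge\delta_k(f,\Lambda^u)^2$ for all $q$ of degree less than $k$. Integrate over the contour at distance $\gamma/2$ from the spectral interval of $\bv A$. Define
\[
h(x)=\frac1{2\pi\ii}\oint\frac{f(s)\,ds}{(s-x)\chi(s)},
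\]
and define $\tilde h$ in the same way from $\tilde\chi$. By Hermite's interpolation formula, $f-q=\tilde\chi\tilde h$ for a real polynomial $q$ of degree less than $t$.

On the contour, $\Pi/|\chi|=O(1/\gamma)$ and $|\chi/\tilde\chi-1|\le\sm$. Hence $\Pi|h(\lambda_j)|=O(M/\gamma^2)$, and $\Pi|\tilde h(x)-h(\lambda_j)|\le M\sm$ for $x\in I_j$. Together with \eqref{eq:lanczos}, this gives
\[
|z_{1,j}|\max_{I_j}|f-q|\le|z_{t+1,j}|\big(\Pi|h(\lambda_j)|+M\sm\big).
\]
Summing squares over the blocks yields $\delta_k(f,\Lambda^u)\le\norm{\Pi\,h(\bv D)\bv q_{t+1}}+M\sm$.

Integrating \eqref{eq:resolvent} against $f$ shows that $\Pi\,h(\bv D)\bv q_{t+1}$ is within $M\sm$ of $(f(\bv D)\bv b-\bv y_t)/\norm{\bv b}$. Finally, $f(\bv D)\bv b=f(\bv A_0)\bv b$, and Cauchy's formula gives $\norm{f(\bv A)-f(\bv A_0)}=O(Mu/\gamma^2)$.
\end{proof}

\section{The degree of stable polynomials}\label{sec:degree}

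It remains to estimate $\rho_k$ on a union of $m$ tiny intervals. We show that geometrically spaced points are essentially the hardest.

\subsection{Lower bound}

\begin{lemma}\label{lem:lower}
Let $p\ge C$, $m\ge2$, and $h=(\ln\kappa)/(m-1)>u$. Put $\Lambda=\{\fl(e^{-jh}):0\le j<m\}$. If $0<\theta<1/2$ and
\begin{equation}\label{eq:hyp}
\frac{\pi\cot(\pi\theta)}{\theta h}\ge\ln(1/u)+\frac C\theta,
\end{equation}
then for every $k$,
\[
\rho_k(\Lambda^u)\ge\exp\Big(-\frac{Ck}{\theta(\kappa^\theta-1)}\Big).
\]
\end{lemma}

\begin{proof}
We construct a measure on $\Lambda^u$ against which each root makes little progress. Let $\ell=\ln(1/u)$, $L=\ln\kappa+u/2$, and $S=\bigcup_{j\in\mathbb Z}[jh-u/2,jh+u/2]$. Write $\langle F\rangle=u^{-1}\int_SF(s)\,ds$.

Give $S\cap[-L,L]$ the density $e^{-\theta s}/u$, and let $\mu$ be the image of this measure under $x=e^{-|s|}$. Then $\mu$ is supported on $\Lambda^u\cap[e^{-L},1]$. Its mass is at least
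\[
\sum_{j=1}^{m-1}e^{\theta jh}\ge\frac{\kappa^\theta-1}{\theta h}.
\]
A competing polynomial is a product of at most $k$ factors $1-x/r$. Projecting $1/r$ onto the segment $[1,e^L]$ does not increase $|1-x/r|$ on the support of $\mu$. Since a maximum is at least an average, it suffices to show that
\begin{equation}\label{eq:root}
\int\ln|1-x/r|\,d\mu(x)\ge-O\big(1/(\theta^2h)\big)\quad\text{for all } r\in[e^{-L},1].
\end{equation}

\noindent\textbf{Discretization.} For continuous integrable $F$ with total variation $\mathrm{TV}(F)$, Euler's summation formula gives $|\langle F\rangle-h^{-1}\int F|\le\mathrm{TV}(F)/2$. For every integrable $F$, we also have $|\langle F\rangle|\le u^{-1}\int|F|$. We apply these bounds to translates of
\[
F(s)=e^{-\theta s}\ln|1-e^s|,\qquad\psi(s)=-\ln(1-e^{-|s|}).
\]
Integration by parts and Euler's principal value integral give $\int F=(\pi/\theta)\cot(\pi\theta)$.

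On $s<0$, the function $F(s)=-\sum_{j\ge1}e^{(j-\theta)s}/j$ decreases from $0$ to $-\infty$. On $s>0$, it rises to a maximum of at most $1/\theta$ and then falls to $0$, because $e^{\theta s}F'(s)$ is decreasing. So $\max(F,-\ell)$ has total variation at most $2\ell+2/\theta$. Since $F(s)=\ln|s|+O(1)$ near zero, the truncation changes $F$ by $O(u)$ in $L^1$. We treat $\psi$ in the same way, truncating it at $\ell$. For all translates, \eqref{eq:hyp} gives
\begin{equation}\label{eq:disc}
\langle F\rangle\ge\frac{\pi\cot(\pi\theta)}{\theta h}-\ell-O(1/\theta)\ge0,
\qquad
\langle\psi\rangle\le\ell+O(1+1/h).
\end{equation}

\noindent\textbf{The ends of the spectrum.} For $r\in[e^{-L},1]$, we claim that
\begin{equation}\label{eq:fold}
1_{|s|\le L}\,e^{-\theta s}\ln|1-e^{-|s|}/r|\ \ge\ r^{-\theta}F(s-\ln r)-1_{s>0}\,2se^{-\theta s}-\psi(s+\ln r).
\end{equation}
The first term on the right is $e^{-\theta s}\ln|1-e^s/r|$. It equals the left side for $-L\le s\le0$, and it is negative for $s<-L$. For $s>0$, we have $\ln|1-e^s/r|\le s-\ln r$, which is at most $2s$ when $s>L$. For $0<s\le L$, use in addition $\ln|1-e^{-s}/r|\ge-s-\ln r-\psi(s+\ln r)$. This proves \eqref{eq:fold}.

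Apply $\langle\cdot\rangle$ to \eqref{eq:fold} and use \eqref{eq:disc}. The integral in \eqref{eq:root} is at least $-O(1/(\theta^2h)+1/\theta+\ell)$. Since $\pi\cot(\pi\theta)\le1/\theta$, hypothesis \eqref{eq:hyp} implies $\ell+1/\theta\le1/(\theta^2h)$. This proves \eqref{eq:root}.
\end{proof}

\subsection{Upper bound}

\begin{lemma}\label{lem:upper}
Let $\kappa\ge3$, and let $\Lambda\subset[1/\kappa,1]$ be any set of $m$ points. Let $\nu>0$ satisfy $\ell:=\ln(1/\nu)-C\ln(m\kappa)>0$. If $0<\theta<1/2$ and
\[
\theta\tan(\pi\theta)\ge\frac{\pi m}{\ell\ln\kappa},
\]
then for $0<\epsilon<1$ we have $\rho_k(\Lambda^\nu)\le\epsilon$ for some $k=O(\kappa^\theta(m\log\kappa+\log(1/\epsilon)))$.
\end{lemma}

\begin{proof}
We may assume $\theta\ge1/(4\ln\kappa)$, since raising $\theta$ to this value changes $\kappa^\theta$ by a constant factor. Let $g=c\kappa^{-\theta}$ and $\delta=g/(m\kappa)$. We choose $C$ so that $\ell\le\ln(\delta^5/\nu)$.

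\medskip\noindent\textbf{Duality.} Sort $\Lambda$ as $\lambda_1<\dots<\lambda_m$ and put
\[
K_{ij}=\ln\frac{|\lambda_i-\lambda_j|+\nu}{\lambda_j}\le\ln(2\kappa).
\]
Suppose that a probability vector $(n_j)$ satisfies $\sum_jK_{ij}n_j\le-g$ for all $i$. Then $\prod_j(1-x/\lambda_j)^{\lceil Nn_j\rceil}$ has degree at most $N+m$ and magnitude at most $e^{-Ng}(2\kappa)^m$ on $\Lambda^\nu$. This proves the lemma.

Otherwise, the minimax theorem gives a probability vector $(w_i)$ with $\sum_iw_iK_{ij}\ge-g$ for all $j$. We derive a contradiction. Replace each $\lambda_j$ by $\lambda_j+j\delta$. Distances only increase, and each $\ln\lambda_j$ increases by at most $g$. The points are now $\delta$-separated in $[1/\kappa,2]$, and $\sum_iw_iK_{ij}\ge-2g$.

\medskip\noindent\textbf{A positive harmonic function.} Define
\[
V(z)=4g+\sum_iw_i\ln\left|\frac{z-\lambda_i+\ii\delta^5}{z}\right|.
\]
For real $x$ with $|x-\lambda_j|\le\delta^3$, the $i^{\text{th}}$ logarithm is at least $K_{ij}-O(\delta^2)$. The $j^{\text{th}}$ is at least $K_{jj}+\ell-O(\delta^2)$. Hence
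\begin{equation}\label{eq:near}
V(x)\ge g+w_j\ell\qquad\text{when } |x-\lambda_j|\le\delta^3.
\end{equation}
At the endpoints $\lambda_j\pm\delta^3$, the same estimate holds for the smaller function $4g+\sum_iw_i\ln|1-\lambda_i/x|$. As a function of $1/x$, this smaller function is concave between consecutive points $1/\lambda_i$, decreasing to the left of all of them, and increasing to their right. So $V\ge g$ on $\R\setminus\{0\}$.

The function $V$ is harmonic in the upper half plane, tends to $4g$ at infinity, and tends to $+\infty$ at zero. By the minimum principle, $V\ge g$ throughout the upper half plane. For $|z|\ge3$ we have $|V(\bar z)-V(z)|=O(\delta^5)<g$. Thus $V$ is also positive and harmonic on $\{|z|>3\}\cup\{\infty\}$.

On the real axis, the upward derivative is $\partial_yV=\sum_jw_j\delta^5/((x-\lambda_j)^2+\delta^{10})$. Consider $\int\partial_yV/V\,dx$. By \eqref{eq:near}, the $j^{\text{th}}$ term contributes at most $\pi/\ell$ from the interval $|x-\lambda_j|\le\delta^3$. All remaining contributions, including those from $x<0$, total at most $2\delta^2/g=O(\theta)$.

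\medskip\noindent\textbf{A growth estimate.} Let $v(t,\varphi)=\ln V(e^{-t+\ii\varphi})$ for $0\le\varphi\le\pi$. Since $V$ is harmonic, $v_{tt}+v_{\varphi\varphi}=-v_t^2-v_\varphi^2$. Put
\[
a(\varphi)=\cos^2(\theta(\pi-\varphi)),\qquad
\bar a=\int_0^\pi a\,d\varphi=\frac\pi2+\frac{\sin(2\pi\theta)}{4\theta},\qquad
I(t)=\int_0^\pi av\,d\varphi.
\]
Integration by parts gives
\[
I''=a(0)v_\varphi(t,0)-v_\varphi(t,\pi)+\int_0^\pi\big(a'v_\varphi-av_\varphi^2-av_t^2\big)\,d\varphi.
\]
Completing squares, $a'v_\varphi-av_\varphi^2\le a'^2/(4a)=\theta^2(1-a)$ and $-v_t^2\le\theta^2-2\theta v_t$. Therefore
\begin{equation}\label{eq:carleman}
I''+2\theta I'\le\cos^2(\pi\theta)\,v_\varphi(t,0)-v_\varphi(t,\pi)+\pi\theta^2.
\end{equation}

We integrate from $t_0=\ln(\theta/3)$ to $t_1=\ln(4\kappa)$. The integrals of $v_\varphi(t,0)$ and $-v_\varphi(t,\pi)$ are integrals of $\partial_yV/V$ over parts of the positive and negative real axes. So the integral of the right side of \eqref{eq:carleman} is at most
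\[
\cos^2(\pi\theta)\frac{\pi m}\ell+\pi\theta^2\ln\kappa+O(\theta)
\ \le\ \big(\theta\sin(\pi\theta)\cos(\pi\theta)+\pi\theta^2\big)\ln\kappa+O(\theta)
\ =\ 2\theta^2\bar a\ln\kappa+O(\theta).
\]
At $t_0$, Harnack's inequality in the variable $3/z$ gives $V\le12g$ and $|v_t|\le3\theta$. At $t_1$, each $q_i=(\lambda_i-\ii\delta^5)/z$ has modulus at least $4$. This gives $V\ge\ln3>1$ and $\partial_tV=\sum_iw_i\operatorname{Re}\,(1-1/q_i)^{-1}>0$. So the integral of the left side of \eqref{eq:carleman} is at least $2\theta\bar a\ln(1/(12g))-O(\theta)$.

Since $\bar a\ge\pi/2$, we conclude that $\ln(1/g)\le\theta\ln\kappa+O(1)$, with a constant independent of $c$. This contradicts $g=c\kappa^{-\theta}$ when $c$ is small.
\end{proof}

\section{Applications}\label{sec:apps}

For lower bounds, we apply Theorem \ref{thm:main} to the set in Lemma \ref{lem:lower}, with $\gamma=\min(h,1)/(2\kappa)$. We first divide $\kappa$ by a constant, so that the resulting matrix has the required condition number. For upper bounds, we scale $\bv A$ by a power of two so that its spectrum lies in $[1/(2\kappa),1]$. This leaves the residuals unchanged.

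\subsection{Iteration counts}

\begin{proof}[Proof of Theorem \ref{thm:sqrt}]
Take $\theta=1/2-1/\ln\kappa$. Then $\kappa^\theta=\sqrt\kappa/e$ and $\cot(\pi\theta)\ge\pi/\ln\kappa$, so \eqref{eq:hyp} holds with $m=\lceil Cp\ln^2\kappa\rceil$. Lemma \ref{lem:lower} gives $\rho_k(\Lambda^u)\ge3\epsilon/2$ for $k=\lfloor c\sqrt\kappa\ln(1/\epsilon)\rfloor$.

Here $k/\gamma\le\poly(p\kappa/\epsilon)$. So the assumed precision suffices for Theorem \ref{thm:main}, and it also gives $u^{1/4}<\epsilon/2$. For fixed $\theta<1/2$, the same argument works with $m=\Theta(p\log\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
The logarithmic derivative of $\theta\tan(\pi\theta)$ is at least $2/\theta$. So changing the right side of \eqref{eq:law} by a factor $1+o(1)$ changes its solution by $o(1)$.

For the upper bound, apply Theorem \ref{thm:green} with $k\le\kappa$. The set appearing there is covered by $m$ intervals of radius $\nu=u\kappa^{O(1)}$. Since $p/\log\kappa\to\infty$, Lemma \ref{lem:upper} applies with $\ell=(1-o(1))\ln(1/u)$. Taking $\epsilon=c/\sqrt\kappa$ gives $k=O(\kappa^{\theta+o(1)}m\log\kappa)=\kappa^{\theta+o(1)}$.

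For the lower bound, fix $\sigma>0$. There is nothing to prove for exponent $\theta-2\sigma$ unless $\theta\ge2\sigma$. In that case $m\ge4\sigma^2\ln\kappa\ln(1/u)$ is large. Hence, for large $\kappa$, hypothesis \eqref{eq:hyp} holds for $m-3$ points and exponent $\theta-\sigma$. Lemma \ref{lem:lower} and Theorem \ref{thm:main} give an admissible system of dimension $O(m)$ that needs at least $\kappa^{\theta-2\sigma}$ iterations. Now let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Apply Theorem \ref{thm:green} and Lemma \ref{lem:upper} with $m\le n$ and $k\le\poly(n\kappa)$. The assumption on $p$ gives $\ell\ge\ln\kappa$. Choose $\theta$ to give equality in the hypothesis of Lemma \ref{lem:upper}. Since $\tan(\pi\theta)\ge\pi\theta$, we have $\theta\ln\kappa\le\sqrt n$. Thus $O(e^{\sqrt n}n\log\kappa)$ iterations suffice.

For the lower bound, use Theorem \ref{thm:sqrt} with $\theta=1/4$, $\ln\kappa=c\sqrt n$, and $p=\lceil C\log(n\kappa)\rceil$. For small $c$ the dimension is at most $n$. Pad $\bv A$ with an identity block and $\bv b$ with zeros.
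\end{proof}

\subsection{Bit complexity}

Exact CG solves a system with $O(n)$ nonzeros in $O(n^2)$ arithmetic operations. Concern that it needs about $n$ bits of precision to do so motivated the solver of Peng and Vempala \cite{PV21}. Kelner \cite{Kel26} recently achieved $\tilde O(n^2)$ bit operations for polynomially conditioned sparse systems, by a method based on $p$-adic lifting. Our results show that no working precision lets standard CG do the same.

\begin{corollary}
For every large $n$ and every $p\ge C\log n$, there is a positive definite system of dimension $\Theta(n)$, with $O(n)$ nonzeros and condition number at most $n^4$, on which Lanczos and CG need $\Omega(n^2/(p\log^2n))$ iterations to halve the residual. If each arithmetic operation is charged $p$ bit operations, the total cost is $\Omega(n^3/\log^2n)$.
\end{corollary}
\begin{proof}
If $p\le cn/\log^2n$, repeat the proof of Theorem \ref{thm:sqrt} with $\kappa=n^4$ and $m=n$. This gives $\Omega(n^2)$ iterations.

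For larger $p$, let $\Lambda$ consist of the rounded extreme points of the Chebyshev polynomial of degree $n-1$ on $[1/(4n^2),1]$. These points are $\Omega(n^{-2})$ apart, and $\Lambda^u$ contains the exact extreme points. By equioscillation, $\rho_{n-1}(\Lambda^u)\ge1/\cosh(1.1)>0.59$. Theorem \ref{thm:main} then forces at least $n$ iterations.
\end{proof}

\section{Conclusions and future work}

In the worst case, stable polynomials determine the convergence of floating point Lanczos and CG. Of the two possibilities raised in \cite{MMS18}, the pessimistic one holds, and \eqref{eq:law} gives its cost.

Our matrices are designed so that their rounding errors are biased, and the constants are too large to give useful examples in double precision. We do not prove that diagonal or typical matrices converge this slowly. The experiments of \cite{GS92} suggest that they do, but a proof seems to require control of unbiased rounding errors along a very long trajectory. Our block also relies on rounding products and sums separately, and we leave open a version for fused multiply-add.

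\appendix

\section{Local errors of the conjugate gradient method}\label{app:cg}

\begin{proof}[Proof of Lemma \ref{lem:cg}]
We track two quantities that vanish in exact arithmetic:
\[
g_t=\frac{\bv r_t^T(\bv d_t-\bv r_t)}{\norm{\bv r_t}^2},\qquad
e_t=\frac{\bv d_t^T\bv D(\bv d_t-\bv r_t)}{\norm{\bv r_t}^2}.
\]
Initially $g_0=e_0=0$. Suppose that $|g_t|,|e_t|\le1/2$. Drop the index $t$, mark the next step by a prime, and normalize so that $\norm{\bv r}=1$. Write $\approx$ for equality up to $u\poly(n/\gamma)$.

Since $\bv r^T\bv d\ge1/2$, we have $\bv d^T\bv D\bv d\ge\gamma/4$. Also, $\bv d^T\bv D\bv d\le(\bv d^T\bv D\bv d)^{1/2}+1/2$, so $\bv d^T\bv D\bv d\le2$. Thus $a>0$, and $a$, $1/a$, $\norm{\bv d}$, $\norm{\bv r'}$ are all at most $\poly(1/\gamma)$. Standard rounding bounds give
\[
a\,\bv d^T\bv D\bv d\approx1,\qquad
\bv r'\approx\bv r-a\bv D\bv d,\qquad
\frac{c}{\norm{\bv r'}^2}\approx1,\qquad
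\frac{\bv d'-\bv r'-c\bv d}{\norm{\bv r'}}\approx\bv 0.
\]
The last two relations are used only when $\bv r'\ne\bv 0$. It follows that $\bv r'^T\bv r\approx ae_t$, and that
\[
g_{t+1}\approx\bv r'^T\bv d\approx g_t,\qquad
e_{t+1}\approx\bv d'^T\bv D\bv d\approx\frac{\bv r'^T(\bv r-\bv r')}a+\frac ca\approx e_t.
\]
By induction, $|g_t|,|e_t|\le\nu$ throughout the run. The local orthogonality bound follows, since $|\bv r'^T\bv r|/a\approx|e_t|$. Expanding $\bv r'=\bv d'-(\bv d'-\bv r')$ gives
\[
1\ge\frac{\bv r'^T\bv D\bv r'}{\norm{\bv r'}^2}\approx\frac1{a'}-2e_{t+1}+\frac ca.
\]
Together with $1/a_0\approx\bv r_0^T\bv D\bv r_0/\norm{\bv r_0}^2$, this proves the bound on the coefficients. Eliminating the search directions shows that, up to an error $\nu\norm{\bv r_t}$,
\[
\bv D\bv r_t=\frac{\bv r_t-\bv r_{t+1}}{a_t}-c_{t-1}\frac{\bv r_{t-1}-\bv r_t}{a_{t-1}}.
\]
After normalization, this is the claimed three-term recurrence.

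Finally, $\bv r'^T\bv D^{-1}\bv r'\approx\bv r^T\bv D^{-1}\bv r-a(1+2g_t)$. So the $\bv D^{-1}$-norm of the residual grows by a factor of at most $1+\nu$ per step, and $\norm{\bv r_t}\le2\gamma^{-1/2}\norm{\bv b}$. Hence $\norm{\bv y_t}\le t\poly(1/\gamma)\norm{\bv b}$. Each step therefore changes $\bv b-\bv D\bv y_t-\bv r_t$ by at most $\nu\norm{\bv b}$, and summing over the steps completes the proof.
\end{proof}

\section{The finite precision upper bound}\label{app:upper}

Chen \cite{Che26} obtains a backward error theorem for Lanczos by iterating Paige's augmentation \cite{Pai09}. The construction needs only the local bounds of Theorem \ref{thm:paige}. We recall it to make clear that it also covers CG.

\begin{proof}[Proof of Theorem \ref{thm:green}]
Take $\bv D=\bv A$. If the method stops early, its residual is at most $\nu\norm{\bv b}$ by \eqref{eq:residual} or Lemma \ref{lem:cg}. Otherwise, rescale the vectors $\bv q_j$ to have exactly unit length, and let $\bv Q_j=[\bv q_1,\dots,\bv q_j]$. Let $\underline{\bv T}$ be $\bv T$ with the row $\beta_{k+1}\bv e_k^T$ appended. Then $\bv A\bv Q_k=\bv Q_{k+1}\underline{\bv T}+O(\nu)$.

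Let $\bv R_j$ be the strict upper triangle of $\bv Q_j^T\bv Q_j$. By Paige's commutator identity (\cite{Pai76}, \cite[\S3.2]{Che26}), the recurrence and local orthogonality bounds imply $\underline{\bv T}\bv R_k=\bv R_{k+1}\underline{\bv T}+O(\nu)$.

Put $\bv S_j=\bv I-(\bv I+\bv R_j)^{-1}$ and $\bv C_j=\bv Q_j(\bv I-\bv S_j)$. Direct expansion gives $\bv S_j^T\bv S_j+\bv C_j^T\bv C_j=\bv I$, so both matrices are contractions. It follows that $\underline{\bv T}\bv S_k=\bv S_{k+1}\underline{\bv T}+O(\nu)$.

Let $\bv V_j$ be the stack of $\bv C_j,\bv C_j\bv S_j,\dots,\bv C_j\bv S_j^k$. Since $\bv S_j$ is strictly upper triangular, $\bv V_{k+1}$ has orthonormal columns, and its first $k$ columns are $\bv V_k$. Moreover,
\[
(\bv I\otimes\bv A)\bv V_k=\bv V_{k+1}\underline{\bv T}+\bv E,\qquad\norm{\bv E}=O(\nu).
\]
The matrix $\bv V_k^T\bv E$ is symmetric. Subtracting $\bv E\bv V_k^T+\bv V_k\bv E^T-\bv V_k\bv V_k^T\bv E\bv V_k^T$ from $\bv I\otimes\bv A$ therefore gives a symmetric matrix on which exact Lanczos produces $\underline{\bv T}$. Its eigenvalues lie in $(\spec\bv A)^{O(\nu)}$.

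The relative residual of this exact computation is $\Pi/|\chi(0)|$. By \eqref{eq:exact}, it is at most $2\gamma^{-1/2}\rho_k((\spec\bv A)^{O(\nu)})$. For Lanczos, \eqref{eq:residual} completes the proof. For CG, we have $\det\bv T=\prod_{t<k}a_t^{-1}$, so
\[
\Pi/|\chi(0)|=\prod_{t<k}\sqrt{c_t}=(1+O(\nu))\norm{\bv r_k}/\norm{\bv b}.
\]
Lemma \ref{lem:cg} transfers the bound to the true residual.
\end{proof}

\end{document}
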